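\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[Cocompact images of the Burau representation]{Cocompact Arithmetic Images of the Burau Representation at Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 22E40; Secondary 20F36, 11E39}

\begin{abstract}
The image of the braid group on $n+1$ strands under the Burau representation at primitive $d$-th roots of unity is known to be arithmetic for $n\geq d$. The proofs use unipotent elements, and there are none when $n\leq d-2$. We prove arithmeticity in this cocompact range for infinitely many $d$: for example, when $d=2^a3^b$ with $a,b\geq 2$ and $n+1\geq 4d/9$. For $d=8,9,10,12$ we prove it for every $n$. The main tool is an arithmeticity criterion for anisotropic unitary groups, obtained by counting points in an orbit.
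\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A subgroup of $GL_N(\Z)$ is called \emph{arithmetic} if it has finite index in the group of integral points of its Zariski closure. Griffiths and Schmid \cite{GS} asked whether monodromy groups of algebraic families have this property. We study the question for the smooth projective models $X$ of the curves
\begin{equation}\label{curve}
y^d=(x-a_1)\cdots(x-a_{n+1}),
\end{equation}
where the $a_i$ are distinct. Moving the branch points gives an action of the braid group $B_{n+1}$ on $H^1(X,\Z)$.

The answer depends on $n$ and $d$. It is positive for $d=2$, by A'Campo \cite{AC}, while the work of Deligne and Mostow \cite{DM,Mo} gives cases where it is negative, such as $d=18$, $n=3$ (see \cite{Mc}). Venkataramana \cite{V1} proved that it is positive for $n\geq 2d$. For the primitive part of the cohomology, the best bound known to us is $n\geq d$. This follows from the third main theorem of Menet and Nguyen \cite{MN}, which extends \cite{V2}.

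These two bounds are proved by constructing unipotent elements, and $n\geq d$ is essentially the limit of that method. For $n\leq d-2$ the primitive part of the monodromy lies in a \emph{cocompact} lattice. As far as we know, arithmeticity has been established in this range only when that lattice is finite or of real rank one. Here we establish it in infinitely many cases of higher rank. One consequence is the following.

\begin{theorem}\label{monodromy}
The monodromy group of the family \eqref{curve} on $H^1(X,\Z)$ is arithmetic if $d=2^a$ with $a\geq 4$ and $n+1\geq 7d/8$, or if $d=2^a3^b$ with $a,b\geq 2$ and $n\geq d/2$.
\end{theorem}

As in \cite{V1}, this is deduced from a statement about the Burau representation.

\subsection{The Burau representation at $d$-th roots of unity}

Let $d\geq 3$, let $q$ be a primitive $d$-th root of unity, and put $E=\Q(q)$ and $K=\Q(q+q^{-1})$. Give $V_n=Ee_1\oplus\cdots\oplus Ee_n$ the Hermitian form $h$, linear in the first variable, with
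\[
h(e_i,e_i)=\frac{(1+q)^2}{q},\qquad h(e_i,e_{i+1})=-(1+q),
\]
and $h(e_i,e_j)=0$ for $|i-j|\geq 2$. This is Squier's form, normalised as in \cite{V1}. In the reduced Burau representation, the standard generators of $B_{n+1}$ act by the complex reflections
\begin{equation}\label{reflection}
s_i(x)=x-\frac{q\,h(x,e_i)}{1+q}\,e_i .
\end{equation}
Thus $s_ie_i=-qe_i$, $s_ie_{i-1}=e_{i-1}+qe_i$ and $s_ie_{i+1}=e_{i+1}+e_i$. Let $\Gamma_n(d)$ be the group they generate. We call it \emph{arithmetic} if it has finite index in the group of all elements of $GL_n(\Z[q])$ which preserve $h$ and fix its radical pointwise. The radical is zero unless $d$ divides $n+1$.

\subsection{Statement of results}

Call a positive integer $\ell$ \emph{admissible} if $\ell=1$, or if $\ell$ is a product $p_1\cdots p_t$ of primes, not necessarily distinct, with
\[
p_1=2,\qquad p_i\leq \tfrac32\,p_1\cdots p_{i-1}\quad(2\leq i\leq t).
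\]
All even numbers $2^a3^b$ are admissible. So is $2^ac$, for any given $c$ and all large $a$. Our main result is

\begin{theorem}\label{main}
Let $(d_0,m_0)$ be one of the pairs
\[
(8,7),\quad (10,7),\quad (12,7),\quad (14,7),\quad (18,8),
\]
and let $d=d_0\ell$ with $\ell$ admissible. Then $\Gamma_n(d)$ is arithmetic whenever
\[
n+1\ \geq\ \frac{m_0}{d_0}\,d .
\]
If in addition $n\leq d-2$, it is a cocompact lattice in a product of real unitary groups of total real rank at least two.
\end{theorem}

For $d=3,4,6$, the group $\Gamma_n(d)$ is arithmetic for all $n$ \cite{V1}. We extend this to further values of $d$.

\begin{theorem}\label{small}
If $d=5,8,9,10$ or $12$, then $\Gamma_n(d)$ is arithmetic for every $n$. The group $\Gamma_n(14)$ is arithmetic for every $n\neq 4$, and $\Gamma_n(18)$ is arithmetic for every $n\geq 7$.
\end{theorem}

The case $d=5$ follows from earlier work. We include it so that all $d$ with $\varphi(d)\leq 4$ are accounted for. Theorem \ref{main} is obtained from Theorem \ref{small} by the second of the following two rules, which hold for all $d$.

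\begin{theorem}\label{propagate}
{\rm [1]} If $n\geq 4$ and $\Gamma_n(d)$ is arithmetic, then $\Gamma_{n'}(d)$ is arithmetic for all $n'\geq n$.

{\rm [2]} Suppose that $m<d$ and that $\Gamma_{m-1}(d)$ is arithmetic. Let $b\geq 2$ and $r=\varphi(bd)/\varphi(d)$. Assume that $m\geq 4r+2$, or that $b=2$ and $m\geq 7$. Then $\Gamma_n(bd)$ is arithmetic for all $n\geq bm-1$.
\end{theorem}

\begin{remark}
Our method needs an arithmetic Deligne--Mostow lattice to start from. It therefore does not lower the bound $n\geq d$ for every $d$; in particular it does not do so for primes $d\geq 7$. We do not decide the case $d=14$, $n=4$, and we do not claim that the ratios in Theorem \ref{main} are optimal.
\end{remark}

\subsection{Description of the proof}

The inductive step of \cite{V1} shows that arithmetic subgroups of the unitary groups of two hyperplanes generate an arithmetic group, assuming that the $K$-rank is at least two and that the hyperplanes share an isotropic vector. We prove the same conclusion for anisotropic forms which have real rank at least two at one place (Theorem \ref{criterion}). If the group generated had infinite index, then property (T) would make an orbit in the $N$-dimensional ambient space have $O(T^{2N-2-\kappa})$ points of size at most $T$, for some $\kappa>0$. By applying first one hyperplane group and then the other, we produce at least $T^{2N-2-\varepsilon}$ such points. The two subgroups need not be congruence subgroups. This matters, because our starting groups have real rank one.

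To pass from $d$ to $bd$, we replace each strand by $b$ parallel strands. This gives an arithmetic subgroup defined over a subfield of $K$. By restriction of scalars it contains a unitary group in three variables over $K$, acting simultaneously on a subspace and on its Galois conjugates. A suitable reflection singles out one of these subspaces, and the normal subgroup theorem lets us discard the others.

Several of the ingredients have precedents. The use of stabilisers of vectors together with strong approximation on quadrics goes back to Kneser \cite{Kn}; see also \cite{ER}. That property (T) forces a gap in the growth of discrete subgroups is due to Corlette, Leuzinger and Quint \cite{Cor,Le,Qu}. Our estimate for the size of an orbit is a form of the Siegel--Weil mass computation; compare \cite{BR}. The use of restriction of scalars to climb a tower of cyclotomic fields was suggested by the catalytic embeddings of quantum circuit synthesis \cite{Am}. Theorem \ref{criterion} is related to Nori's question on discrete groups containing a lattice of a smaller group, for which see \cite{CV}.

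\subsection{Organisation of the paper}

Section \ref{alg} lists the general theorems we use, and Section \ref{unitary} proves the criterion. Section \ref{burau} contains the computations with the Burau representation. Theorems \ref{main}--\ref{propagate} are proved in Sections \ref{proofsmall} and \ref{proofmain}, and Theorem \ref{monodromy} in Section \ref{cover}. Section \ref{app} gives applications to complex reflection groups and hypergeometric groups.

\section{Algebraic groups}\label{alg}

In this section and the next, $K$ is any totally real number field and $E$ is a totally imaginary quadratic extension of $K$. The letter $v$ denotes a real place of $K$. For $\alpha\in E$, we write $|\alpha|_v$ for the usual modulus of $\alpha$ in $E\otimes_KK_v\simeq\C$. The absolute norm of a fractional ideal $\fa$ is $\Nm\fa$, and $\A$, $\A_f$ are the adeles and finite adeles of $K$. For a $K$-group $H$ put $H_\infty=\prod_vH(K_v)$.

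Let $(V,h)$ be a Hermitian space over $E$ which is \emph{definite at some real place}. Every subspace $W$ is then nondegenerate, and we regard $SU(W)$ as the subgroup of $SU(V)$ fixing $W^\perp$ pointwise. We use the following results, in which $H=SU(W)$ and $\dim W\geq 2$.

\begin{enumerate}
\item[(A)] \emph{Compactness} \cite[Ch.~4]{PR}. Arithmetic subgroups of $H$ are cocompact lattices in $H_\infty$.
\item[(B)] \emph{Strong approximation} \cite[Ch.~7]{PR}. If $W$ is indefinite at $v_0$, then $H(K_{v_0})H(K)$ is dense in $H(\A)$. Hence $H(\A_f)=\cK H(K)$ for each compact open subgroup $\cK$. Also, each arithmetic subgroup projects densely to the connected group $\prod_{v\neq v_0}H(K_v)$.
\item[(C)] \emph{Tamagawa number} \cite[Ch.~IV]{We}. The Tamagawa volume of $H(\A)/H(K)$ is $1$.
\item[(D)] \emph{Normal subgroup theorem} \cite[Ch.~VIII]{Ma}. If $H_\infty$ has real rank at least two, a noncentral normal subgroup of an arithmetic subgroup of $H$ has finite index.
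\item[(E)] \emph{Decay of matrix coefficients} \cite{Cow,Oh}. Let $p,p'\geq 2$ and fix a maximal compact subgroup $\mathcal C$ of $SU(p,p')$. There are $C,\kappa>0$ such that
\[
|\langle\pi(g)f,f\rangle|\leq C\|g\|^{-\kappa}\|f\|^2
\]
for every unitary representation $\pi$ of $SU(p,p')$ without nonzero invariant vectors, and every $\mathcal C$-fixed vector $f$.
\item[(F)] \emph{Landherr's theorem} \cite[Ch.~10]{Sch}. Nondegenerate Hermitian spaces over $E$ are classified by dimension, determinant and signatures, the only relation being that the signatures determine the signs of the determinant. In particular, one such space embeds isometrically in another of strictly larger dimension if it does so at every real place.
\end{enumerate}

A unit of $O_E$ with $u\bar u=1$ is a root of unity. Hence the special unitary group of an $O_E$-lattice has finite index in its unitary group.

\section{Unitary groups}\label{unitary}

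Let $\Gamma\subset U(V)(K)$ preserve an $O_E$-lattice $L$ in $V$. We say that a subspace $W$ is \emph{full} (for $\Gamma$) if $\Gamma\cap SU(W)$ is an arithmetic subgroup of $SU(W)$. We say that $W$ is \emph{large} if, at some real place, it has signature $(p,p')$ with $p,p'\geq 2$.

\begin{theorem}\label{criterion}
Let $V$ be large, and definite at some real place. Let $\Gamma\subset U(V)(K)$ preserve a lattice. If two distinct hyperplanes of $V$ are full, then $V$ is full.
\end{theorem}

Put $N=\dim V\geq 4$, and fix a place $v_0$ at which the signature $(p,p')$ has $p,p'\geq 2$. Choose a Euclidean norm $\|\cdot\|_v$ on each complex space $V_v=V\otimes_KK_v$, and set
\[
B(T,R)=\{x\in V:\ \|x\|_{v_0}\leq RT,\quad \|x\|_v\leq R\text{ for }v\neq v_0\}.
\]
The parameter $T$ will be large, and constants implied by $\ll$ do not depend on it.

\subsection{An upper bound for groups of infinite index}

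\begin{lemma}\label{upper}
Let $G=SU(V)$, and let $\Gamma\subset G(K)$ preserve a lattice and project densely to $G'=\prod_{v\neq v_0}G(K_v)$. Suppose that a hyperplane $w^\perp$ is full, but $V$ is not. Then there is $\kappa>0$ such that, for every fixed $R$,
\[
\#\bigl(\Gamma w\cap B(T,R)\bigr)\ll T^{2N-2-\kappa}.
\]
\end{lemma}

\begin{proof}
The space $G_\infty/\Gamma$ has infinite volume. A function on it which is invariant under $G(K_{v_0})$ lifts to a function on $G'$ invariant under a dense subgroup, so it is constant almost everywhere. Hence (E) applies to the representation $\pi$ of $G(K_{v_0})$ on $L^2(G_\infty/\Gamma)$. We may assume $\kappa\leq 1$.

Choose an orthogonal basis of $V_{v_0}$ with Hermitian norms $\pm1$, one of whose members is a multiple of $w$. Let $\mathcal C=S(U(p)\times U(p'))$ be the corresponding maximal compact subgroup. Let $a_t$ be the hyperbolic rotation, with eigenvalues $e^{\pm t}$, in the plane spanned by $w$ and a basis vector of the opposite sign. We claim that for each compact $\Omega\subset G_\infty$ and $t\geq 0$,
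\begin{equation}\label{elements}
\#(\Gamma\cap\Omega a_t\Omega)\ll e^{(2N-2-\kappa)t}.
\end{equation}
Take a compact neighbourhood $U_0$ of $1$ in $G_\infty$, and a compact set $U=\mathcal CU$ containing $U_0\Omega$ and $U_0\Omega^{-1}$. The function $f(g\Gamma)=\sum_{\gamma\in\Gamma}1_U(g\gamma)$ is square integrable and $\mathcal C$-fixed, and
\[
\langle\pi(a_t)f,f\rangle=\sum_{\gamma\in\Gamma}\operatorname{vol}(a_tU\cap U\gamma).
\]
If $\gamma=\omega_1a_t\omega_2$ with $\omega_i\in\Omega$, then $a_tU\cap U\gamma$ contains $(a_tU_0\cap U_0a_t)\omega_2$. The eigenvalues of $\operatorname{Ad}a_t$ less than $1$ are $e^{-t}$, with real multiplicity $2N-4$, and $e^{-2t}$, with multiplicity one. So this set has volume $\gg e^{-(2N-2)t}$, and (E) gives \eqref{elements}.

The group $\mathcal C$ is transitive on products of spheres about $0$ in $\C^p\times\C^{p'}$. Hence any $x\in G(K_{v_0})w$ lies in $\mathcal Ca_tw$ for some $t\geq0$ with $e^t\ll\|x\|_{v_0}$. There is thus a compact set $\Omega_1\subset G_\infty$, depending on $R$, such that each $\gamma w\in B(T,R)$ lies in $\Omega_1a_jw$ for an integer $0\leq j\leq\log T+O(1)$. This says that $\gamma\in\Omega_1a_jH_\infty$, where $H=SU(w^\perp)$. By (A), $H_\infty=\Omega_2(\Gamma\cap H)$ with $\Omega_2$ compact. Without changing $\gamma w$, we may therefore take $\gamma\in\Omega_1a_j\Omega_2$. Now sum \eqref{elements} over $j$.
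\end{proof}

\subsection{Lower bounds for arithmetic groups}

Let $W\subset V$ have dimension $k\geq 3$ and be indefinite at $v_0$. Fix a basis of $W$. For $0\neq y\in W$, let $\fc(y)$ be the fractional ideal of $E$ generated by the coordinates of $y$.

\begin{lemma}\label{lower}
Let $\Delta$ be an arithmetic subgroup of $H=SU(W)$.

{\rm [1]} For each nonzero $y\in W$ there is $R$ with $\#(\Delta y\cap B(T,R))\gg T^{2k-2}$.

{\rm [2]} There are $c,C>0$ with the following property. Let $0\neq y\in W$, put $\nu=h(y,y)$, and suppose that $y^\perp\cap W$ is indefinite at $v_0$. Then
\[
\#\bigl\{x\in\Delta y:\ \|x\|_v\leq C|\nu|_v^{1/2}\text{ for all }v\bigr\}\ \geq\ c\left(\frac{\prod_v|\nu|_v}{\Nm\fc(y)}\right)^{k-1}.
\]
\end{lemma}

\begin{proof}
Let $M=SU(y^\perp\cap W)$, the stabiliser of $y$, and let $\nu=h(y,y)$. The quadric $X_\nu=\{x:h(x,x)=\nu\}$ is the homogeneous space $H/M$. Fix a translation invariant volume form $dx$ on the $2k$-dimensional $K$-space $W$. Dividing it by the differential of $h(x,x)$ gives an invariant volume form on $X_\nu$. This defines measures $\mu_v$ and $\mu_\fp$ at the real and finite places.

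[1] Let $B$ be the subset of $\prod_vX_\nu(K_v)=H_\infty y$ on which $\|x\|_{v_0}\leq T$, and $\|x\|_v\leq 2\|y\|_v$ for $v\neq v_0$. At $v_0$ we have an indefinite quadratic form in $2k$ real variables, so $B$ has measure $\gg T^{2k-2}$. By unfolding, the integral of $\#(g\Delta y\cap B)$ over $g\in H_\infty/\Delta$ is a fixed positive multiple of this measure. By (A), there is $g$ in a fixed compact set with $\#(\Delta y\cap g^{-1}B)\gg T^{2k-2}$. This proves [1].

[2] Both sides of the inequality are unchanged when $y$ is multiplied by an element of $E^\times$. So we may assume that $\fc(y)$ belongs to a fixed finite set of representatives of the ideal classes. Let $\Lambda$ be the $O_E$-span of the chosen basis, $\cK=\prod\cK_\fp$ its stabiliser in $H(\A_f)$, and $\Delta_1=H(K)\cap\cK$. Finitely many left translates of $\Delta$ cover $\Delta_1$. After changing $c$ and $C$, it therefore suffices to treat $\Delta=\Delta_1$.

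We first show that
\begin{equation}\label{local}
\prod_\fp\mu_\fp(\cK_\fp y)\geq c_1>0,
\end{equation}
with $c_1$ independent of $y$. Call a vector of $\Lambda_\fp$ primitive if it is nonzero modulo every prime of $E$ above $\fp$. Outside a finite set $S$ independent of $y$, the prime $\fp$ is odd and unramified in $E$, the lattice $\Lambda_\fp$ is unimodular and has $dx$-volume one, and $y$ is primitive.

For $\fp\notin S$, the group $\cK_\fp$ is transitive on the primitive vectors of norm $\nu$. If $\fp$ splits, this is the elementary fact that $SL_k(O_{K,\fp})$, for $k\geq3$, is transitive on the pairs formed by a primitive vector and a primitive covector with given pairing. Suppose $\fp$ is inert. If $\nu$ is a unit, $y$ spans a unimodular line. If not, Hensel's lemma gives an isotropic $y'\in\Lambda_\fp$ with $h(y,y')=1$, and $y,y'$ span a unimodular plane. In either case the Gram matrix depends only on $\nu$, and the orthogonal complement is nonzero and has an orthonormal basis. Transitivity follows, since the determinant can be corrected on the complement.

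Let $P$ be the order of the residue field at $\fp\notin S$. A nondegenerate quadratic form in $2k$ variables over this field takes each value at least $P^{2k-1}-P^k$ times. At most $2P^k$ vectors modulo $\fp$ are imprimitive. Each primitive solution is a smooth point, and its lifts have measure $P^{1-2k}$. Thus
\[
\mu_\fp(\cK_\fp y)\geq 1-3P^{1-k}\geq 1-3P^{-2},
\]
and the product of these bounds is positive.

Now let $\fp\in S$, and let $W^\circ\subset W\otimes_KK_\fp$ be the open set of vectors whose component at each prime above $\fp$ is nonzero. The vector $y$ lies in a fixed compact subset of $W^\circ$, and $x\mapsto h(x,x)$ is a submersion on $W^\circ$. The map $(g,x)\mapsto(x,gx)$ is a submersion from $\cK_\fp\times W^\circ$ to the manifold of pairs in $W^\circ$ with equal norms, including norm zero. Indeed, over an algebraic closure, $SL_k$ is transitive on the pairs formed by a nonzero vector and a nonzero covector with given pairing. So the image of this map is a neighbourhood of the diagonal. Each point of $W^\circ$ therefore has a compact open neighbourhood $U$ in which vectors of equal norm are $\cK_\fp$-equivalent. Shrink $U$ to a small box in local coordinates, one of which is $h(x,x)$. Then all nonempty sets $U\cap X_\nu$ have the same positive measure. By compactness, $\mu_\fp(\cK_\fp y)$ is bounded below. This proves \eqref{local}.

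Next let
\[
B=\prod_v\bigl\{x\in X_\nu(K_v):\|x\|_v\leq C_0|\nu|_v^{1/2}\bigr\}.
\]
For a large fixed $C_0$, rescaling to the quadrics $X_{\pm1}(K_v)$ shows that $B$ has measure at least $c_2\prod_v|\nu|_v^{k-1}$, with $c_2>0$ fixed. For $g\in H(\A)$ put
\[
F(g)=\#\{x\in H(K)y:\ gx\in B\times\cK y\}.
\]
The Tamagawa measures on $H(\A)$, $M(\A)$ and $H(\A)y$ are compatible \cite[\S2.4]{We}. By unfolding and (C), the average of $F$ over $H(\A)/H(K)$ is the Tamagawa measure of $B\times\cK y$. By \eqref{local}, this is at least $c_3\prod_v|\nu|_v^{k-1}$. The function $F$ is left $\cK$-invariant. By (A) and (B), $H(\A)=(\Omega\times\cK)H(K)$ for a fixed compact $\Omega\subset H_\infty$. So for some $g\in\Omega$, at least $c_3\prod_v|\nu|_v^{k-1}$ points of $H(K)y\cap\cK y$ lie in $g^{-1}B$.

It remains to see that $H(K)y\cap\cK y=\Delta_1y$. Suppose $\gamma y=uy$ with $\gamma\in H(K)$ and $u\in\cK$. Then $u^{-1}\gamma\in M(\A_f)$. By hypothesis (B) applies to $M$, so $u^{-1}\gamma=u'\beta$ with $u'\in\cK$ and $\beta\in M(K)$. Then $\gamma\beta^{-1}\in\Delta_1$ and $\gamma\beta^{-1}y=\gamma y$.
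\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

We use two elementary estimates.
\begin{enumerate}
\item[(i)] A fractional ideal $\fa$ of $E$ has $O(1+\prod_vr_v^2/\Nm\fa)$ elements in any product of discs of radii $r_v$.
\item[(ii)] For $0\neq\beta\in O_K$ and $\varepsilon>0$, the equation $\xi\bar\xi=\beta$ has $O_\varepsilon(\Nm(\beta O_E)^\varepsilon)$ solutions in $O_E$.
\end{enumerate}
For (i), the difference $\xi$ of two distinct elements has $\prod_v|\xi|_v^2\geq\Nm\fa$, which bounds their distance at $v_0$ from below. For (ii), the ideal $\xi O_E$ divides $\beta O_E$, and it determines a solution $\xi$ up to a root of unity.

Replace $\Gamma$ by $\Gamma\cap SU(V)$. Let $W=w^\perp$ and $W'$ be the two full hyperplanes, with $w\in L$. Put $\Delta=\Gamma\cap SU(W)$ and $\Delta'=\Gamma\cap SU(W')$. Both hyperplanes are indefinite at $v_0$.

\subsubsection*{Step 1: density away from $v_0$}
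By (B), the closure of the projection of $\Gamma$ to $G'$ contains $SU(W_v)$ and $SU(W'_v)$ for each $v\neq v_0$. As a real representation of $SU(W_v)$,
\[
\mathfrak{su}(V_v)=\mathfrak{su}(W_v)\oplus\R\oplus W_v
\]
is a sum of three inequivalent irreducibles. The first two form the stabiliser of $W_v$, and the third generates the Lie algebra. Since $SU(W'_v)$ does not stabilise $W_v$, the two subgroups generate $SU(V_v)$. Thus $\Gamma$ projects densely to $G'$.

By Lemma \ref{upper}, it now suffices to show that for each $\varepsilon>0$ there is $R'$ with
\begin{equation}\label{goal}
\#\bigl(\Gamma w\cap B(T,R')\bigr)\gg T^{2N-2-\varepsilon}.
\end{equation}
Fix a small $\eta>0$.

\subsubsection*{Step 2: the orbit under $\Delta'$}
Write $w=w_0+y'$ with $w_0\perp W'$ and $y'\in W'$. Then $y'\neq 0$, because $W\neq W'$. By Lemma \ref{lower}[1], there is $R$ such that $\mathcal S=\Delta'w\cap B(T,R)$ has $\gg T^{2N-4}$ elements.

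Choose an orthogonal basis $u_0,\dots,u_{N-2}$ of $W'$ with $u_0\in Ey'$. Then $u_1,\dots,u_{N-2}$ is a basis of $W\cap W'$. Scale the $u_i$ so that the orthogonal projection of $L$ to $W'$ has integral coordinates. Each $x\in\mathcal S$ has the form $w_0+\sum x_iu_i$, where $x_i\in O_E$ and
\[
|x_i|_{v_0}\ll T,\qquad |x_i|_v\ll1\ \ (v\neq v_0),\qquad \sum_{i=0}^{N-2}h(u_i,u_i)x_i\bar x_i=h(y',y').
\]
By (ii), if all but one of the $x_i$ are given, the remaining one has $O(T^{\eta/2})$ possible values.

Let $\fa(x)$ be the ideal generated by $x_1,\dots,x_{N-2}$. If it is nonzero, its norm is $O(T^2)$. By (i), and since $N-2\geq2$, the number of $x\in\mathcal S$ with $\fa(x)=0$ or $\Nm\fa(x)>T^\eta$ is
\[
\ll T^{\eta/2}\Bigl(1+\sum_{\Nm\fa>T^\eta}(T^2/\Nm\fa)^{N-2}\Bigr)\ll T^{2N-4-\eta/2}.
\]
Remove these from $\mathcal S$. There remain $\gg T^{2N-4}$ elements.

\subsubsection*{Step 3: inner products with $w$}
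Put $\alpha(x)=h(x,w)/h(w,w)$. On $\mathcal S$ this is a nonconstant affine function of $x_0$. Given $x_0$, there are $O(T^{2(N-3)})$ choices for $x_1,\dots,x_{N-3}$, and then $O(T^{\eta/2})$ for $x_{N-2}$. So $\alpha$ takes $\gg T^{2-\eta/2}$ different values on $\mathcal S$. They lie in a fixed fractional ideal, and satisfy $|\alpha|_{v_0}\ll T$ and $|\alpha|_v\ll1$ for $v\neq v_0$.

By (i), only $O(T^{2-2\eta})$ of them have $|\alpha|_{v_0}<T^{1-\eta}$. For $v\neq v_0$, the annulus $|1-\alpha\bar\alpha|_v<T^{-\eta}$ is covered by $O(T^\eta)$ discs of radius $T^{-\eta}$, so it contains only $O(T^{2-\eta})$ of them. We are left with $\gg T^{2-\eta/2}$ values such that
\begin{equation}\label{values}
|\alpha|_{v_0}\geq T^{1-\eta},\qquad |1-\alpha\bar\alpha|_v\geq T^{-\eta}\quad(v\neq v_0).
\end{equation}

\subsubsection*{Step 4: the orbits under $\Delta$}
For each of these values $\alpha$, choose $x\in\mathcal S$ with $\alpha(x)=\alpha$, and write $x=\alpha w+y$ with $y\in W$. Then
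\[
\nu=h(y,y)=(1-\alpha\bar\alpha)\,h(w,w).
\]
By \eqref{values}, the orthogonal vectors $w$ and $y$ have norms of opposite signs at $v_0$. So $y^\perp\cap W$ has signature $(p-1,p'-1)$ there, and is indefinite.

Compute $\fc(y)$ in a fixed orthogonal basis of $W$ containing $u_1,\dots,u_{N-2}$. The corresponding coordinates of $y$ are $x_1,\dots,x_{N-2}$, so $\Nm\fc(y)\leq\Nm\fa(x)\leq T^\eta$. With $\delta=[K:\Q]$, we get from \eqref{values} that
\[
\prod_v|\nu|_v\Big/\Nm\fc(y)\gg T^{2-(\delta+2)\eta}.
\]
Also $|\nu|_{v_0}\ll T^2$, and $|\nu|_v\ll 1$ for $v\neq v_0$. By Lemma \ref{lower}[2], the set $\Delta x=\alpha w+\Delta y$ has $\gg T^{(2-(\delta+2)\eta)(N-2)}$ points in $B(T,R')$. Here $R'$ and the implied constant are independent of $\alpha$ and $T$.

The sets $\Delta x$ lie in $\Gamma w$, and they are disjoint for different $\alpha$. Hence
\[
\#\bigl(\Gamma w\cap B(T,R')\bigr)\gg T^{\,2N-2-\eta/2-(\delta+2)(N-2)\eta}.
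\]
For small $\eta$ this gives \eqref{goal}, and the theorem follows. \qed

\subsection{The inductive step}

\begin{corollary}\label{step}
Let $V$ be definite at some real place, and let $\Gamma\subset U(V)(K)$ preserve a lattice. Let $V'\subset V$ be large, and let $W$ be a full hyperplane of $V'$. If some $g\in\Gamma$ preserves $V'$ but not $W$, then $V'$ is full.
\end{corollary}

\begin{proof}
The hyperplane $gW$ of $V'$ is also full. Apply Theorem \ref{criterion} to $\Gamma\cap SU(V')$.
\end{proof}

\section{Properties of the Burau representation}\label{burau}

We return to the notation of the introduction.

\subsection{Signatures}

The real places of $K$ correspond to the embeddings $q\mapsto e^{2\pi ik/d}$ with $0<k<d/2$ and $k$ prime to $d$. We speak of ``the place $k$''.

\begin{lemma}\label{signature}
At the place $k$, the form on $V_n$ has exactly $\lceil (n+1)k/d\rceil-1$ negative eigenvalues, and at least as many positive ones. It is degenerate if and only if $d$ divides $n+1$, and then its radical is a line. When it is nondegenerate, $V_n$ is absolutely irreducible under $\Gamma_n(d)$.
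\end{lemma}

\begin{proof}
Put $\phi=\pi k/d$. In the basis $e^{ij\phi}e_j$, the Gram matrix is $2\cos\phi\,(2\cos\phi-A_n)$, where $A_n$ is the adjacency matrix of a path with $n$ vertices. The eigenvalues of $A_n$ are $2\cos(\pi j/(n+1))$ for $1\leq j\leq n$. This gives the assertions about the form. In the nondegenerate case, a nonzero invariant subspace fails to be orthogonal to some $e_i$. By \eqref{reflection} it contains $e_i$, and then all the $e_j$.
\end{proof}

So for $n\leq d-2$ the space $V_n$ is definite at the place $1$, and Section \ref{unitary} applies to it. It is large if $(n+1)k>2d$ for some place $k$. The greatest place $k$ is $(d-1)/2$, $d/2-1$ or $d/2-2$, according as $d$ is odd, divisible by $4$, or twice an odd number. For $d\geq 7$ it satisfies
\begin{equation}\label{greatest}
k/d>1/3\quad\text{if }d\neq10,\qquad k/d=3/10\quad\text{if }d=10.
\end{equation}

\subsection{Roots}

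A \emph{root} is a vector $e=\gamma e_i$ with $\gamma\in\Gamma_n(d)$. The reflection $s_e$, defined by \eqref{reflection} with $e$ in place of $e_i$, equals $\gamma s_i\gamma^{-1}$ and so lies in $\Gamma_n(d)$. If $x=\sum_{i\leq l}x_ie_i$ with $l<n$, then $s_{l+1}x=x+qx_le_{l+1}$ and $s_{l+1}^{-1}x=x+x_le_{l+1}$. By induction,
\begin{equation}\label{roots}
\sum_{i=j}^{l}q^{c_i}e_i\ \text{ is a root if }c_j=0\text{ and all }c_{i+1}-c_i\in\{0,1\}.
\end{equation}
We also recall that the full twist $(s_1\cdots s_n)^{n+1}$ acts on $V_n$ by the scalar $q^{n+1}$. In particular, $(s_is_{i+1})^3$ acts by $q^3$ on $Ee_i+Ee_{i+1}$, and it fixes the vectors orthogonal to this plane.

\subsection{The known cases}

\begin{proposition}[\cite{V1,MN}]\label{known}
The group $\Gamma_n(d)$ is arithmetic for $n\geq d$. If $\Gamma_{d-2}(d)$ is arithmetic, so is $\Gamma_{d-1}(d)$.
\end{proposition}

\begin{proof}
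For $d=3,4,6$, all $n$ are treated in \cite{V1}. For other $d$, with $n\geq d$ and $d\nmid n+1$, apply the third main theorem of \cite{MN}, with all exponents equal to $1$ and with a subset consisting of $d$ of the branch points.

It remains to pass from $n-1$ to $n$ when $d\mid n+1$. We recall the argument of \cite{V1}. If $J$ is the radical, then $V_n=V_{n-1}\oplus J$, and the isometries fixing $J$ pointwise form the group $\operatorname{Hom}(V_{n-1},J)\rtimes U(V_{n-1})$. The full twist of $B_n$ acts on $V_{n-1}$ by $q^{-1}$, and $s_n$ does not preserve $V_{n-1}$. Their commutator is therefore a nonzero element of $\operatorname{Hom}(V_{n-1},J)$. Its conjugates under $\Gamma_{n-1}(d)$ generate a $\Z[q]$-module, which has full rank by irreducibility. So $\Gamma_n(d)$ is arithmetic if $\Gamma_{n-1}(d)$ is.
\end{proof}

\begin{proposition}[Deligne--Mostow]\label{seeds}
The group $\Gamma_n(d)$ is arithmetic for $n\leq n_0$ in the following cases.
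\[
\begin{array}{c|cccccc}
d&5&8&9&10&12&14\\ \hline
n_0&3&4&3&5&3&3\\
k&2&3&4&3&5&5
\end{array}
\]
\end{proposition}

\begin{proof}
By Lemma \ref{signature}, $V_n$ is definite at every place other than the listed place $k$. If it is definite there too, the integral unitary group is finite. Otherwise $d<(n+1)k<2d$, and the integral unitary group embeds at $k$ as a lattice in $U(n-1,1)$. We must show that the image of $\Gamma_n(d)$ is also a lattice.

Up to finite index and scalars, this image is the Deligne--Mostow group with $n+1$ weights equal to $k/d$ and one weight $2-(n+1)k/d$; see \cite{Mc}. By \cite{DM,Mo}, it is a lattice when Mostow's condition $\Sigma$INT holds. For these weights the condition requires that $d-2k$ divide $2d$, and that $nk-d$ divide $d$ if $nk>d$. In the six columns, $d-2k$ equals $1,2,1,4,2,4$. The sets of positive values of $nk-d$ are $\{1\}$, $\{1,4\}$, $\{3\}$, $\{2,5\}$, $\{3\}$, $\{1\}$. So the condition holds.
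\end{proof}

\subsection{Cabling}\label{cabling}

Let $2\leq m<d$ and $b\geq2$. In this subsection $q$ is a primitive root of unity of order $bd$, and $V=V_{bm-1}$, $\Gamma=\Gamma_{bm-1}(bd)$. Note that $V$ is definite at one place. Put $Q=q^b$, $E_0=\Q(Q)$ and $K_0=K\cap E_0$. Let
\[
I=\sum_{b\nmid i}Ee_i,\qquad W=I^\perp .
\]
The orthogonal projections $f_j$ of $e_{jb}$ to $W$, for $1\leq j\leq m-1$, form a basis of $W$. Put $W_0=\sum_jE_0f_j$. Let $h_0$ be the form on $W$ defined by the formulas of the introduction, with $Q,f_j$ in place of $q,e_j$. Thus $(W_0,h_0)$ is the space on which $\Gamma_{m-1}(d)$ acts.

\begin{lemma}\label{cable}
We have $h|_W=c\,h_0$ for some $c\in K^\times$. The group $\Gamma$ contains a finite index subgroup of $\Gamma_{m-1}(d)$, acting $E$-linearly on $W=W_0\otimes_{E_0}E$ and trivially on $I$.
\end{lemma}

\begin{proof}
Embed $V$ in the unreduced Burau representation by $e_i=u_i-u_{i+1}$. There $s_iu_i=(1-q)u_i+qu_{i+1}$, $s_iu_{i+1}=u_i$, and $s_i$ fixes the other $u_l$. Put $C_i=s_{i+b-1}\cdots s_{i+1}s_i$. Then
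\[
C_iu_i=(1-q)\sum_{l=0}^{b-1}q^lu_{i+l}+Qu_{i+b},\qquad C_iu_l=u_{l-1}\quad(i<l\leq i+b).
\]
So $S_1=C_1C_2\cdots C_b$ satisfies, for $1\leq i\leq b$,
\[
S_1u_i=(1-q)\sum_{l=1}^{b}q^{l-1}u_l+Qu_{i+b},\qquad S_1u_{i+b}=u_i,
\]
and it fixes the remaining $u_l$. Define $S_j$ by shifting all indices by $(j-1)b$.

For $1\leq i<b$ we get $S_1e_i=Qe_{i+b}$ and $S_1e_{i+b}=e_i$. Hence the $S_j$ preserve $I$ and act on it through a finite monomial group. Modulo $I$, the $u_i$ with $(j-1)b<i\leq jb$ have a common image $U_j$, and
\[
S_jU_j=(1-Q)U_j+QU_{j+1},\qquad S_jU_{j+1}=U_j .
\]
The image of $f_j$ is $U_j-U_{j+1}$. So the $S_j$ act on $W\simeq V/I$ as the generators of $\Gamma_{m-1}(d)$. The kernel of the action on $I$ is the required subgroup. Both $h|_W$ and $h_0$ are invariant under the $S_j$, so they are proportional by absolute irreducibility.
\end{proof}

\section{Proof of Theorems \ref{small} and \ref{propagate}[1]}\label{proofsmall}

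\begin{proposition}\label{spread}
Let $n\leq d-2$. If some large subspace of $V_n$ is full for $\Gamma_n(d)$, then $\Gamma_{n'}(d)$ is arithmetic for all $n'\geq n$.
\end{proposition}

\begin{proof}
By Proposition \ref{known} we may assume $n'\leq d-2$. The elements $s_1,\dots,s_n$ fix the orthogonal complement of $V_n$ in $V_{n'}$. So the given subspace is also full for $\Gamma_{n'}(d)$. Let $W$ be a maximal full subspace of $V_{n'}$ containing it. If $W\neq V_{n'}$, then by irreducibility some $s_i$ does not preserve $W$. By \eqref{reflection}, $e_i\notin W$, and $s_i$ preserves the large space $W+Ee_i$. This space is full by Corollary \ref{step}, which is a contradiction.
\end{proof}

Corollary \ref{step}, applied to $V_n\subset V_{n+1}$ and $g=s_{n+1}$, now gives the following.

\begin{corollary}\label{next}
Suppose that $n\leq d-3$, that $\Gamma_n(d)$ is arithmetic, and that $(n+2)k>2d$ for some place $k$. Then $\Gamma_{n'}(d)$ is arithmetic for all $n'\geq n$.
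\end{corollary}

\subsection{Proof of Theorem \ref{small}}

For $d=5$, combine Propositions \ref{seeds} and \ref{known}. For $d=8,9,10,12$, the numbers $(n_0+2)k$ in Proposition \ref{seeds} are $18,20,21,25$. Each exceeds $2d$, so Corollary \ref{next} applies.

Let $d=14$. The cases $n\leq3$ are in Proposition \ref{seeds}. At the place $5$, the space $V_5$ has signature $(3,2)$, so its subspace $V'=e_5^\perp$ has signature $(2,2)$. It contains the full hyperplane $V_3$. The element $g=(s_4s_5)^3$ preserves $Ee_5$, and hence $V'$. It does not preserve $V_3$, because $ge_3-e_3$ is a nonzero vector of $Ee_4+Ee_5$. So $V'$ is full by Corollary \ref{step}, and Proposition \ref{spread} gives all $n\geq5$.

Let $d=18$. Apply Lemma \ref{cable} to $\Gamma_3(9)$, with $m=4$ and $b=2$. Here $E_0=E$, so $W=\{e_1,e_3,e_5,e_7\}^\perp\subset V_7$ is full. It is a hyperplane of $V'=\{e_1,e_3,e_5\}^\perp$. At the place $5$, the space $V_7$ has signature $(5,2)$, so $V'$ has signature $(2,2)$. The element $(s_5s_6)^3$ preserves $V'$. It does not preserve $Ee_7$, which is the orthogonal complement of $W$ in $V'$. So $V'$ is full, and Proposition \ref{spread} gives all $n\geq7$. \qed

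\subsection{Proof of Theorem \ref{propagate}[1]}

If $n\geq d-2$, use Proposition \ref{known}. If $d=10$, use Theorem \ref{small}. In the remaining cases $d\geq n+3\geq7$, and \eqref{greatest} gives a place with $(n+2)k\geq 6k>2d$. Apply Corollary \ref{next}. \qed

\section{Proof of Theorems \ref{propagate}[2] and \ref{main}}\label{proofmain}

We assume the hypotheses of Theorem \ref{propagate}[2] and use the notation of Subsection \ref{cabling}. By Proposition \ref{spread}, it suffices to find a large full subspace of $V$. By Lemma \ref{cable}, $\Gamma$ contains an arithmetic subgroup $\Delta_0$ of the $K_0$-group $SU(W_0,h_0)$, acting trivially on $I$.

The group $\mathcal G=\operatorname{Gal}(E/E_0)$ has order $r$. It acts semilinearly on $W$, with fixed space $W_0$, and $h_0(\tau x,\tau y)=\tau h_0(x,y)$ for $\tau\in\mathcal G$.

If $r=1$, then $b=2$, $d$ is odd and $W$ is full. It is also large, since $d>m\geq6$ gives $m(d-1)/2>2d$. We assume from now on that $r\geq2$.

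\subsection{Enlarging the field}

\begin{proposition}\label{field}
Let $W_1\subset W$ be a three-dimensional $E$-subspace, and let $e\in V$ be a root. Suppose that
\begin{enumerate}
\item[(a)] the spaces $\tau W_1$, for $\tau\in\mathcal G$, are pairwise orthogonal;
\item[(b)] $e$ is orthogonal to $\tau W_1$ for $\tau\neq1$, but not to $W_1$;
\item[(c)] $V'=W_1+Ee$ has signature $(2,2)$ at some real place.
\end{enumerate}
Then $V'$ is full for $\Gamma$.
\end{proposition}

\begin{proof}
For $g\in SU(W_1)(K)$, viewed as a map of $W$, put
\[
\tilde g=\prod_{\tau\in\mathcal G}\tau g\tau^{-1}=1+\sum_{\tau\in\mathcal G}\tau(g-1)\tau^{-1}.
\]
The factors lie in the groups $SU(\tau W_1)$, which commute by (a). Since $\tilde g$ commutes with $\mathcal G$, it lies in $SU(W_0)(K_0)$. The second formula shows that $g\mapsto\tilde g$ is a homomorphism of algebraic groups after restriction of scalars to $\Q$. So there is an arithmetic subgroup $\Delta$ of $SU(W_1)$ which preserves $\sum_i O_Ee_i$ and satisfies $\tilde g\in\Delta_0$ for all $g\in\Delta$.

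By (b) we have $ge=\tilde ge$. Therefore, for $g\in\Delta$,
\[
gs_eg^{-1}=s_{ge}=\tilde gs_e\tilde g^{-1}\in\Gamma .
\]
Let $\Theta\subset U(V')$ be generated by $\Delta$ and $s_e$. We have shown that the normal closure $\mathcal N$ of $s_e$ in $\Theta$ is contained in $\Gamma$.

By (b) and (c), $s_e$ preserves $V'$ but not its hyperplane $W_1$. So $V'$ is full for $\Theta$, by Corollary \ref{step}. In particular $\Theta$ does not preserve the line $Ee$, and there is $g\in\Delta$ with $ge\notin Ee$. The element $s_{ge}s_e^{-1}$ of $\mathcal N\cap SU(V')$ is nontrivial and fixes a plane of $V'$ pointwise, so it is not central. By (D), $\mathcal N\cap SU(V')$ has finite index in $\Theta\cap SU(V')$. Hence $V'$ is full for $\Gamma$.
\end{proof}

It remains to construct $W_1$ and $e$.

\subsection{The case $b=2$ and $m\geq7$}

Here $d$ is even, $d\geq 8$, and $\mathcal G=\{1,\tau\}$ with $\tau q=-q$. The space $I$ is spanned by the mutually orthogonal vectors $e_1,e_3,e_5,\dots$. So it is positive definite at every place, and
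\[
f_j=e_{2j}+\frac{e_{2j-1}+qe_{2j+1}}{1+q}.
\]
This gives $h(f_j,f_j)=q+q^{-1}$ and $h(f_j,f_{j+1})=-q$. Hence the vectors $g_j=q^jf_j$, for $1\leq j\leq6$, have Gram matrix $q+q^{-1}-A_6$. They satisfy $\tau g_j=(-1)^jg_j$.

Let $W_1$ be spanned by $g_1+g_6$, $g_2+g_5$ and $g_3+g_4$. Then $\tau W_1$ is spanned by the vectors $g_j-g_{7-j}$. These two spaces are the eigenspaces of the isometry $g_j\mapsto g_{7-j}$, so (a) holds.

By \eqref{roots}, $e=e_6+e_7+qe_8$ is a root. Its projection to $W$ is
\[
y=f_3+qf_4=q^{-3}(g_3+g_4)\in W_1,
\]
so (b) holds. The vector $z=e-y\in I$ is nonzero, because $h(e,e_5)\neq0$. Thus $V'$ is the orthogonal sum of $W_1$ and the positive line $Ez$.

The eigenvector $(\sin(\pi lj/7))_j$ of $A_6$ is symmetric under $j\mapsto7-j$ exactly when $l$ is odd. So at the embedding $q\mapsto e^{2\pi ik/(2d)}$, the signs of $W_1$ are those of
\[
\cos(\pi k/d)-\cos(\pi l/7),\qquad l=1,3,5.
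\]
Condition (c) therefore holds if $k$ is prime to $2d$ and $3/7<k/d<5/7$. If $4\mid d$, take $k=d/2+1$. Otherwise $d\geq10$, and we take $k=d/2+2$.

\subsection{The case $m\geq4r+2$}

By \eqref{roots}, the vector
\[
e=\sum_{i=b}^{rb}q^{\lfloor i/b\rfloor-1}e_i
\]
is a root. Its projection to $W$ is $y=\sum_{j=1}^rq^{j-1}f_j$. Let $Y_0$ be the $E_0$-span of $f_1,\dots,f_r$, and let $Z_0$ be its orthogonal complement in $W_0$. Write $Y,Z$ for their $E$-spans. By Vandermonde's determinant, the vectors $\tau y$ form a basis of $Y$. So there is $y^*\in Y$ with
\begin{equation}\label{dual}
h_0(y^*,y)=1,\qquad h_0(y^*,\tau y)=0\quad(\tau\neq1).
\end{equation}

The dimension of $Z_0$ is $t=m-1-r\geq3r+1\geq7$. Let $k$ be the greatest place of $K_0$. By Lemma \ref{signature}, the number of negative eigenvalues of $(Z_0,h_0)$ at $k$ is $\lfloor mk/d\rfloor-\lfloor(r+1)k/d\rfloor$. This lies between $\lfloor tk/d\rfloor$ and $\lceil tk/d\rceil$. By \eqref{greatest} we have $3/10\leq k/d<1/2$, so $Z_0$ has at least two eigenvalues of each sign at $k$. Fix a place $v$ of $K$ above $k$.

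For $\lambda\in K^\times$, let $T_\lambda$ be the Hermitian form $\operatorname{Tr}_{E/E_0}(\lambda\alpha\bar\beta)$ on the $E_0$-space $E$. At a real place of $K_0$, its signs are the signs of $\lambda$ at the $r$ places above it. The signs of an element of $K^\times$ can be prescribed freely. So we can choose $\lambda_1,\lambda_2,\lambda_3\in K^\times$ such that
\begin{itemize}
\item $c\lambda_1,c\lambda_2,c\lambda_3$ have signs $+,-,-$ at $v$, where $c$ is as in Lemma \ref{cable};
\item $T_{\lambda_1}\oplus T_{\lambda_2}\oplus T_{\lambda_3}$ embeds in $(Z_0,h_0)$ at each real place of $K_0$.
\end{itemize}
These requirements are compatible, because the first uses at most two signs of each kind and $\dim Z_0>3r$.

For $x\in W$, define $\iota_x:E\to W_0$ by $\iota_x(\alpha)=\sum_\tau\tau(\alpha x)$. The map $x\mapsto\iota_x$ identifies $Z$ with $\operatorname{Hom}_{E_0}(E,Z_0)$, and likewise for $Y$. Put
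\[
F(\alpha,\beta)=T_{\lambda_1}(\alpha,\beta)-h_0(\iota_{y^*}\alpha,\iota_{y^*}\beta).
\]
Multiply $\lambda_1$ by a large positive integer. Then $F$ is nondegenerate with the same signatures as $T_{\lambda_1}$, and $h(e,e)-c/\lambda_1$ is positive at $v$.

By Landherr's theorem, $F\oplus T_{\lambda_2}\oplus T_{\lambda_3}$ embeds isometrically in $Z_0$. Write the embedding as $(\iota_{z_1},\iota_{z_2},\iota_{z_3})$ with $z_i\in Z$, and put
\[
x_1=y^*+z_1,\qquad x_2=z_2,\qquad x_3=z_3 .
\]
For all $\alpha,\beta\in E$ we then have
\[
\sum_{\sigma,\tau\in\mathcal G}\sigma(\alpha)\overline{\tau(\beta)}\,h_0(\sigma x_i,\tau x_j)
=h_0(\iota_{x_i}\alpha,\iota_{x_j}\beta)
=\delta_{ij}\sum_{\sigma\in\mathcal G}\sigma(\lambda_i\alpha\bar\beta).
\]
By linear independence of characters, $h_0(\sigma x_i,\tau x_j)=\delta_{ij}\delta_{\sigma\tau}\,\sigma(\lambda_i)$. So $W_1=Ex_1+Ex_2+Ex_3$ satisfies (a), and $h$ has signature $(1,2)$ on it at $v$. Condition (b) follows from \eqref{dual} and $Z\perp Y$. Finally, $e$ is orthogonal to $x_2$ and $x_3$, while $h(e,x_1)=c$ and $h(x_1,x_1)=c\lambda_1$. The component of $e$ orthogonal to $W_1$ thus has norm $h(e,e)-c/\lambda_1$, which is positive at $v$. This proves (c), and completes the proof of Theorem \ref{propagate}[2]. \qed

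\subsection{Proof of Theorem \ref{main}}

Write $\ell=p_1\cdots p_t$ as in the definition of admissibility, and put $P_i=p_1\cdots p_i$, with $P_0=1$. We show by induction on $i$ that $\Gamma_n(d_0P_i)$ is arithmetic for $n+1\geq m_0P_i$. The case $i=0$ is contained in Theorem \ref{small}. For $i\geq1$, apply Theorem \ref{propagate}[2] to $d_0P_{i-1}$, with $m=m_0P_{i-1}$ and $b=p_i$. When $i=1$ we have $b=2$ and $m\geq7$. When $i\geq2$ we have $r\leq p_i$, and so
\[
4r+2\leq6P_{i-1}+2\leq7P_{i-1}\leq m .
\]
This completes the induction. For $n\leq d-2$, cocompactness follows from (A). The real rank is at least two because, in each case, the proof has exhibited a large subspace of $V_n$. \qed

\section{Cyclic coverings and proof of Theorem \ref{monodromy}}\label{cover}

We prove the conclusion for all $d$ and $n$ as in Theorem \ref{main} with $\ell>1$ and $n\geq d/2$. The choices $d_0=8$ and $d_0=18$ give Theorem \ref{monodromy}. Note that $n+1\geq14$.

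We use two results of \cite{V1}. First \cite[\S7]{V1}, $H_1(X,\Q)$ is the direct sum, over the divisors $j\geq2$ of $d$, of the Burau representations at primitive $j$-th roots of unity, each taken modulo its invariant vectors. Let $G_j$ be the special unitary group of the $j$-th summand, over $K_j=\Q(\cos(2\pi/j))$; for $j=2$ it is the symplectic group. Second \cite[\S2.7]{V1}, suppose that each $(G_j)_\infty$ has real rank at least two, and that the pairs $(K_j,G_j)$ are pairwise non-isomorphic. Then a subgroup of $\prod_jG_j(O_{K_j})$ has finite index as soon as all its projections do.

Pass to the finite index subgroup of $B_{n+1}$ on which all the determinants are $1$. Its projections have finite index: use \cite{AC} for $j=2$, Proposition \ref{known} for $3\leq j\leq d/2$, and Theorem \ref{main} for $j=d$.

The rank condition is clear for $j=2$. For $j=3,4,6$ it follows from Lemma \ref{signature}, since $n+1>2j$. For any other $j$ there is a place with $k/j\geq3/10$, and then $(n+1)k>2j$, so the same lemma applies.

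For $j\geq3$, the pair $(K_j,G_j)$ determines the $j$-th cyclotomic field. So two pairs could be isomorphic only for indices $j$ and $2j$ with $j$ odd. By Lemma \ref{signature}, the least real rank of a factor of $(G_j)_\infty$ is $\lceil(n+1)/j\rceil-1$. This differs from the value for $2j$, because $n+1>j$. Hence the monodromy on $H_1(X,\Z)$ is arithmetic, and by duality so is the monodromy on $H^1(X,\Z)$. \qed

\section{Applications}\label{app}

\subsection{Complex reflection groups}

McMullen \cite[Question 5.6]{Mc} asked when the Burau image at a single complex number $q$ is a lattice in the corresponding real unitary group. For $d=8,10,12$ the field $K$ has two real places, and $V_n$ is definite at one of them if $n\leq d-2$. Theorem \ref{small} and Lemma \ref{signature} therefore give the following twelve lattices of higher rank.

\begin{corollary}
In each case below, the $n$ complex reflections $s_1,\dots,s_n$ generate a cocompact arithmetic lattice in $U(p,p')$.
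\[
\begin{array}{c|c|l}
q&n&(p,p')\\ \hline
e^{2\pi i\cdot3/8}&5,6&(3,2),\ (4,2)\\
e^{2\pi i\cdot3/10}&6,7,8&(4,2),\ (5,2),\ (6,2)\\
e^{2\pi i\cdot5/12}&4,\dots,10&(2,2),\ (3,2),\ (4,2),\ (4,3),\ (5,3),\ (5,4),\ (6,4)
\end{array}
\]
\end{corollary}

\subsection{Monodromy of type ${}_nF_{n-1}$}

Let $k$ be prime to $d$, and let $n\leq d-2$. By the argument with Levelt's theorem in \cite[\S8.2]{V1}, the Burau image at $q=e^{2\pi ik/d}$ is the monodromy group of the hypergeometric equation with parameters
\[
\alpha=\Bigl(\frac kd+\frac1{n+1},\dots,\frac kd+\frac n{n+1}\Bigr),\qquad
\beta=\Bigl(\frac kd+\frac1n,\dots,\frac kd+\frac{n-1}n,\,1\Bigr).
\]
Theorem \ref{main} thus gives hypergeometric groups of unbounded degree $n$, over fields of unbounded degree, which are cocompact arithmetic lattices of higher rank in the product of their archimedean unitary groups.

\begin{thebibliography}{Cow}

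\bibitem[AC]{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979), 318--327.

\bibitem[Am]{Am} M. Amy, A. N. Glaudell, S. Kelso, W. Maxwell, S. S. Mendelson and N. J. Ross, \emph{Exact synthesis of multiqubit Clifford-cyclotomic circuits}, arXiv:2311.07741.

\bibitem[BR]{BR} M. Borovoi and Z. Rudnick, \emph{Hardy--Littlewood varieties and semisimple groups}, Invent. Math. 119 (1995), 37--66.

\bibitem[CV]{CV} I. Chatterji and T. N. Venkataramana, \emph{Discrete linear groups containing arithmetic groups}, arXiv:0905.1813.

\bibitem[Cor]{Cor} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. 102 (1990), 521--541.

\bibitem[Cow]{Cow} M. Cowling, \emph{Sur les coefficients des repr\'esentations unitaires des groupes de Lie simples}, Lecture Notes in Math. 739, Springer, 1979, 132--178.

\bibitem[DM]{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.

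\bibitem[ER]{ER} I. V. Erovenko and A. S. Rapinchuk, \emph{Bounded generation of $S$-arithmetic subgroups of isotropic orthogonal groups over number fields}, J. Number Theory 119 (2006), 28--48.

\bibitem[GS]{GS} P. Griffiths and W. Schmid, \emph{Recent developments in Hodge theory: a discussion of techniques and results}, in Discrete Subgroups of Lie Groups and Applications to Moduli, Oxford Univ. Press, 1975, 31--127.

\bibitem[Kn]{Kn} M. Kneser, \emph{Normalteiler ganzzahliger Spingruppen}, J. Reine Angew. Math. 311/312 (1979), 191--214.

\bibitem[Le]{Le} E. Leuzinger, \emph{Kazhdan's property (T), $L^2$-spectrum and isoperimetric inequalities for locally symmetric spaces}, Comment. Math. Helv. 78 (2003), 116--133.

\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem[Mc]{Mc} C. T. McMullen, \emph{Braid groups and Hodge theory}, Math. Ann. 355 (2013), 893--946.

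\bibitem[MN]{MN} G. Menet and D.-M. Nguyen, \emph{Representations of braid groups via cyclic covers of the sphere: Zariski closure and arithmeticity}, arXiv:2310.10401.

\bibitem[Mo]{Mo} G. D. Mostow, \emph{Generalized Picard lattices arising from half-integral conditions}, Publ. Math. IH\'ES 63 (1986), 91--106.

\bibitem[Oh]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002), 133--192.

\bibitem[PR]{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem[Qu]{Qu} J.-F. Quint, \emph{Propri\'et\'e de Kazhdan et sous-groupes discrets de covolume infini}, Travaux Math\'ematiques 14 (2003), 143--151.

\bibitem[Sch]{Sch} W. Scharlau, \emph{Quadratic and Hermitian Forms}, Springer, 1985.

\bibitem[V1]{V1} T. N. Venkataramana, \emph{Image of the Burau representation at $d$-th roots of unity}, Ann. of Math. 179 (2014), 1041--1083.

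\bibitem[V2]{V2} T. N. Venkataramana, \emph{Monodromy of cyclic coverings of the projective line}, Invent. Math. 197 (2014), 1--45.

\bibitem[We]{We} A. Weil, \emph{Adeles and Algebraic Groups}, Progress in Math. 23, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
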